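\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage[left=2.5cm,right=2.5cm,top=3cm,bottom=3cm]{geometry}
\usepackage[utf8]{inputenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{corol}{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\sh}{\operatorname{sh}}
\newcommand{\Confdim}{\operatorname{Confdim}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tC}{\widetilde{C}}
\newcommand{\mm}{\mathfrak{m}}

\begin{document}

\title{Shafarevich dimension of representations into hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a complex projective manifold, and let $\rho$ be a non-elementary homomorphism from $\pi_1(X)$ to a word hyperbolic group $G$. We prove that the Shafarevich variety of $\rho$ is either a curve, or has dimension at most half the conformal dimension of $\partial G$. Compact ball quotients attain this bound in every dimension $n\geq 2$, and the bound remains valid for ball quotients with cusps. In particular, if $\partial G$ has conformal dimension less than $4$, then $\rho$ comes from a fibration onto a hyperbolic orbifold curve. We also prove that a discrete non-elementary action of Shafarevich dimension $n \geq 2$ on a proper $\mathrm{CAT}(-1)$ space has critical exponent at least $2n$, the entropy of the complex hyperbolic $n$-space.
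\end{abstract}

\section{Introduction}

A Kähler metric of negative curvature has strong consequences for the algebraic geometry of a projective manifold. Brunebarbe, Klingler and Totaro \cite{BKT13} use such metrics to produce symmetric differentials, and Cadorel \cite{Cad16} extends their method to the singular metrics carried by compactified ball quotients. When no metric is given, one tries to obtain it from the fundamental group. For linear representations, harmonic maps and Hodge theory make this possible, and they also bound the number of complex directions that a representation can detect (see \cite{Zuo99}). The model of such a bound is the following theorem of Carlson and Toledo.

\begin{thm}[\cite{CT89}] \label{thmCT}
Any continuous map from a compact Kähler manifold to a closed real hyperbolic manifold factors, up to homotopy, through a circle or a compact Riemann surface.
\end{thm}

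Linear representations do not see all of the fundamental group: Hu and Wu \cite{HW26} have recently constructed projective surfaces whose fundamental group is infinite and has no non-trivial linear representation. It is therefore natural to ask what remains true when the only negative curvature available is the coarse one of a word hyperbolic group. The Bochner formula of Siu and Sampson \cite{Siu80, Sam86} requires a sign on the complexified curvature of the target, so it does not even apply to all negatively curved manifolds. Factorization theorems are known for actions on trees \cite{GS92}, for groups with suitable cuts \cite{DG05}, and for actions on cube complexes \cite{DP19}, but a general hyperbolic group has none of these structures.

Our purpose is to give a bound which holds for all hyperbolic groups. Let $X$ be a projective manifold, and let $\rho$ be a homomorphism defined on $\pi_1(X)$. The \emph{Shafarevich dimension} $\sh(\rho)$ is the codimension of the largest subvariety through a very general point whose fundamental group has finite image under $\rho$ (see Section \ref{sectshaf}). If $G$ is a non-elementary hyperbolic group, we write $\Confdim(\partial G)$ for the Ahlfors regular conformal dimension of its boundary. This is a finite quasi-isometry invariant of $G$, which goes back to Pansu \cite{Pan89}.

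\begin{thm} \label{thmconf}
Let $X$ be a complex projective manifold, let $G$ be a word hyperbolic group, and let $\rho : \pi_1(X) \longrightarrow G$ be a homomorphism with non-elementary image. Then
$$
\sh(\rho) \leq \max \left( 1, \; \tfrac{1}{2} \Confdim(\partial G) \right).
$$
\end{thm}

To our knowledge, it was not known before that $\sh(\rho)$ is bounded in terms of $G$. The inequality is sharp in every dimension. Indeed, if $X$ is a compact quotient of the ball $\mathbb B^n$, $n \geq 2$, and $\rho$ is the identity, then $\sh(\rho) = n$ and the boundary has conformal dimension $2n$ \cite{Pan89}. We make no assumption on $\pi_2(X)$, nor on the map induced by $\rho$ in cohomology.

The complex hyperbolic space is also extremal for the growth of orbits. With holomorphic sectional curvature $-4$, it is a $\mathrm{CAT}(-1)$ space, and its lattices have critical exponent $2n$.

\begin{thm} \label{thmcat}
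Let $X$ be a complex projective manifold, let $(Y,o)$ be a pointed proper $\mathrm{CAT}(-1)$ space, and let $\rho : \pi_1(X) \longrightarrow \mathrm{Isom}(Y)$ have discrete non-elementary image $\Gamma$. If $n = \sh(\rho) \geq 2$, then
$$
\sum_{g \in \Gamma} e^{-2n \, d(o, g o)} = + \infty.
$$
In particular, the critical exponent of $\Gamma$ is at least $2n$.
\end{thm}

For instance, if $Y$ is a Hadamard manifold of dimension $m$ with sectional curvature in $[-a^2, -1]$, then $\sh(\rho) \leq \max(1, (m-1)a/2)$, whatever the pinching. Theorem \ref{thmcat} can be compared with a result of Connell, McReynolds and Wang \cite[Theorem 1.5]{CMW23}, conjectured by Dey and Kapovich: a complete complex hyperbolic manifold containing a compact complex subvariety of dimension $n$ has critical exponent at least $2n$. In our statement, the target has no complex or even smooth structure.

The first case of Theorem \ref{thmconf} is a factorization theorem in the spirit of Theorem \ref{thmCT}, whose hypothesis depends only on the quasi-isometry class of the target.

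\begin{corol} \label{corolfib}
In the situation of Theorem \ref{thmconf}, assume that $\Confdim(\partial G) < 4$. Then $X$ admits a holomorphic fibration onto a hyperbolic orbifold curve $B$ such that $\rho$, taken modulo a finite normal subgroup of its image, factors through $\pi_1^{orb}(B)$.

In particular, if $\pi_1(X)$ is a non-elementary hyperbolic group, then either it is a cocompact Fuchsian group modulo a finite normal subgroup, or its boundary has conformal dimension at least $4$.
\end{corol}

With $2$ in place of the optimal value $4$, the last assertion follows from Gromov's theorem on the first $\ell^2$-Betti number of Kähler groups \cite{Gro89, ABR92}, combined with the work of Bourdon and Pajot \cite{BP03}.

Theorem \ref{thmconf} also restricts the hyperbolic quotients of complex hyperbolic lattices, cocompact or not.

\begin{corol} \label{corolball}
\begin{enumerate}
\item If $X$ is a projective manifold of dimension $n \geq 2$ and Picard number one, then every non-elementary hyperbolic quotient $G$ of $\pi_1(X)$ satisfies $\Confdim(\partial G) \geq 2n$. For a compact ball quotient of Picard number one, such as a fake projective plane, the conformal dimension therefore never decreases when passing to such a quotient.
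\item Theorem \ref{thmconf} remains true if $X$ is a quotient of $\mathbb B^n$, $n \geq 2$, by a torsion free non-cocompact lattice with unipotent parabolic elements.
\end{enumerate}
\end{corol}

All these results come from a single statement, in which the group is arbitrary. For a group $\Gamma$ and $p \geq 1$, let $\mathcal B_p(\Gamma)$ be the space of bounded functions $f : \Gamma \longrightarrow \mathbb R$ such that
$$
\sum_{g \in \Gamma} |f(gs) - f(g)|^p < +\infty \quad \text{for all } s \in \Gamma.
$$
This space is stable under left translations. A \emph{mean} on it is a linear form $\mm$ such that $\inf f \leq \mm(f) \leq \sup f$ for all $f$.

\begin{thm} \label{thmmean}
Let $X$ be a complex projective manifold, and let $\rho : \pi_1(X) \longrightarrow \Gamma$ be a surjective homomorphism with $n = \sh(\rho) \geq 2$. Then $\mathcal B_{2n}(\Gamma)$ carries a mean which is invariant under left translations.
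\end{thm}

Let us describe the proof. We may assume that $\dim X = n$. Let $\tX$ be the $\Gamma$-cover of $X$, and let $\tC \subset \tX$ be the preimage of a complete intersection curve. The $L^2$ sections of an ample line bundle which vanish to order $t$ at a point $x \in \tC$ are small on a region of volume $O(t^n)$ in $\tX$. We use them to build a Kähler metric on $\tC \times \tX$ which concentrates a mass $t^n$ in these regions. If $f$ is a function on $\tX$ with gradient in $L^{2n}$, then its Dirichlet energy on such a region is $o(t^{n-1})$. The key point is that \emph{lowering a Kähler potential can only decrease the energy of harmonic extensions}. Hence $f$ has an extension of small energy for the new metric, and we show that the average of this extension over the concentrated mass hardly depends on $x$. In the limit, this average is the invariant mean.

Several ingredients have earlier sources. The use of $L^2$ sections vanishing along a compact subvariety of a covering space comes from Napier and Ramachandran \cite{NR98}, and the quotient of a product of covers by the diagonal action appears in \cite{OAI26}. Partial Bergman kernels and the regions where they are small are studied in \cite{RS17}. Our monotonicity statement rests on the integration by parts of Siu and Sampson; a related variation formula, for eigenvalues, is used in \cite{AJK15}. The link between boundaries and $\ell^p$ gradients is due to Bourdon and Pajot \cite{BP03}, and the role given to invariant means is similar to the one they have in \cite{BIP21}.

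We do not treat non-projective Kähler manifolds, nor quasi-projective ones with infinite local monodromy. We also leave open whether equality in Theorems \ref{thmconf} and \ref{thmcat} characterizes complex hyperbolic lattices.

\section{Shafarevich maps and Galois covers} \label{sectshaf}

\subsection{The Shafarevich dimension}

Let $X$ be a connected projective manifold, let $\rho : \pi_1(X) \longrightarrow \Gamma$ be onto, and let $\tX \longrightarrow X$ be the associated Galois cover. We say that an irreducible subvariety $Z \subset X$ is \emph{$\rho$-finite} if the fundamental group of its normalization has finite image in $\Gamma$. These subvarieties are exactly the images of the compact irreducible analytic subsets of $\tX$.

By Campana \cite{Cam94} and Kollár \cite{Kol93}, there is a dominant rational map $X \dashrightarrow \mathrm{Sh}_\rho(X)$, the \emph{Shafarevich map}, with the following properties. It restricts to a proper morphism with connected fibers between dense Zariski open subsets. Moreover, an irreducible subvariety through a very general point is $\rho$-finite if and only if it is contained in the fiber through this point. We have $\sh(\rho) = \dim \mathrm{Sh}_\rho(X)$, and this number is positive if $\Gamma$ is infinite.

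\begin{lem} \label{lemreduction}
It suffices to prove Theorem \ref{thmmean} when $\Gamma$ is non-amenable, $\dim X = n$, and some point $x_0 \in \tX$ lies on no compact irreducible analytic subset of positive dimension.
\end{lem}

\begin{proof}
An amenable group has an invariant mean on all bounded functions, so we may discard this case. Let $F$ be the fiber of the Shafarevich map through a very general point $x$. It has codimension $n$. A general complete intersection $X'$ of dimension $n$ and of high degree through $x$ is smooth, and meets $F$ in a finite set. By the Lefschetz theorem, $\pi_1(X')$ maps onto $\Gamma$. A $\rho$-finite subvariety of $X'$ through $x$ lies in $F \cap X'$, so it is a point. We replace $X$ by $X'$, and let $x_0$ be a lift of $x$.
\end{proof}

These assumptions are in force until the end of Section \ref{sectmean}.

\subsection{A covering of $C \times X$} \label{sectcover}

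Let $C \subset X$ be a general complete intersection curve of high degree through the image of $x_0$. It is smooth and $\pi_1(C)$ maps onto $\Gamma$, so its preimage $\tC \subset \tX$ is connected. We set
$$
W = \tC \times \tX, \qquad M = W / \Gamma,
$$
where $\Gamma$ acts diagonally. The manifold $M$ has dimension $n+1$. It is a non-compact covering space of $C \times X$, and a fiber bundle over $C$ with fiber $\tX$. The pairs $(x, x)$, for $x \in \tC$, define a section $\Sigma \subset M$ of this bundle. This is a \emph{compact} curve, isomorphic to $C$, with conormal bundle $\Omega_X|_C$.

Let $L$ be an ample line bundle on $X$, endowed with a metric whose Chern form $\omega$ is Kähler. Let $\omega_1$ and $\omega_2$ be the pull-backs of $\omega|_C$ and $\omega$ by the two projections. For any integer $t \geq 1$, we consider on $M$ the line bundle $L_t$ and its Chern form $\omega_t$ given by
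$$
L_t = L^{t}|_C \boxtimes L, \qquad \omega_t = t \, \omega_1 + \omega_2.
$$
Note that $\omega_t^{n+1} = (n+1) \, t \, \omega_1 \wedge \omega_2^n$. \\

\textbf{Terminology.}
\begin{enumerate}
\item We normalize $dd^c = \frac{i}{2\pi} \partial \overline{\partial}$, so that $(dd^c \log |z|^2)^n$ is the Dirac mass at the origin of $\mathbb C^n$.
\item An object on $M$ and its pull-back to $W$ are denoted by the same letter. Functions and forms on $\tC$ or $\tX$ are also seen as living on $W$.
\item The symbol $\lesssim$ denotes an inequality up to a multiplicative constant which is independent of $t$, and of the parameter $\lambda$ introduced in Section \ref{sectmetrics}.
\end{enumerate}

\section{Dirichlet energy in a Kähler class}

In this section, we compare the solutions of a Dirichlet problem for two cohomologous Kähler metrics. The estimate does not depend on the size of the potential or of its derivatives, but only on its sign.

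\begin{prop} \label{propmonotone}
Let $U$ be a relatively compact open subset with smooth boundary in a connected non-compact Kähler manifold of dimension $n+1$, with Kähler form $\theta$. Let $\varphi \leq 0$ be a smooth function with compact support in $U$, such that $\theta + dd^c \varphi$ is Kähler. Let $f \in \mathcal C^\infty(\overline U, \mathbb R)$, and let $u$ be the function which is harmonic on $U$ for $\theta + dd^c \varphi$ and equal to $f$ on $\partial U$. Then
$$
\int_U du \wedge d^c u \wedge (\theta + dd^c \varphi)^n \; \leq \; \int_U df \wedge d^c f \wedge \theta^n.
$$
\end{prop}

\begin{proof}
For $s \in [0,1]$, let $\theta_s = \theta + s \, dd^c \varphi$, and let $u_s$ be the solution of
$$
dd^c u_s \wedge \theta_s^n = 0 \text{ on } U, \qquad u_s = f \text{ on } \partial U.
$$
By elliptic regularity, $u_s$ is smooth on $\overline U$ and depends smoothly on $s$. Let $e(s) = \int_U du_s \wedge d^c u_s \wedge \theta_s^n$. Then
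$$
e'(s) = 2 \int_U d\dot u_s \wedge d^c u_s \wedge \theta_s^n + n \int_U du_s \wedge d^c u_s \wedge dd^c \varphi \wedge \theta_s^{n-1}.
$$
The first integral vanishes by Stokes' formula, since $u_s$ is harmonic and $\dot u_s = 0$ on $\partial U$. In the second one, we integrate by parts twice. Since $\varphi$ has compact support, and $dd^c (du_s \wedge d^c u_s) = - (dd^c u_s)^2$, we get
$$
e'(s) = - n \int_U \varphi \, (dd^c u_s)^2 \wedge \theta_s^{n-1}.
$$
The eigenvalues $\mu_i$ of $dd^c u_s$ with respect to $\theta_s$ have sum zero. Hence the form $(dd^c u_s)^2 \wedge \theta_s^{n-1}$ has the sign of $\sum_{i \neq j} \mu_i \mu_j = - \sum_i \mu_i^2 \leq 0$. As $\varphi \leq 0$, we find $e'(s) \leq 0$. Thus $e(1) \leq e(0)$, and $e(0)$ is at most the energy of $f$ by Dirichlet's principle.
\end{proof}

\section{Kähler metrics concentrated along a curve}

We now construct the potentials to which Proposition \ref{propmonotone} will be applied.

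\subsection{A partial Bergman kernel}

\begin{prop} \label{propbergman}
After replacing $L$ by a fixed power, there exists for every $t \geq 1$ a smooth function $b = b_t : M \longrightarrow [0,1]$ with the following properties:
\begin{enumerate}
\item $b$ tends to $1$ at infinity, and $\int_M (1 - b) \, \omega_t^{n+1} \lesssim t^{n+1}$;
\item $db \wedge d^c b \lesssim \omega_t$, and $- dd^c \log b \lesssim \omega_t$ on $\{ b > 0 \}$;
\item $\{ b = 0 \}$ is a compact analytic subset, and $b = O(\mathrm{dist}(\cdot, \Sigma)^{2t})$ near $\Sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $H$ be the Hilbert space of holomorphic sections of $L_t$ on $M$ which are $L^2$ for the volume form $\omega_t^{n+1}$. We first estimate its evaluation maps, uniformly in $t$.

Let $p \in M$. By compactness of $C$ and $X$, we can choose coordinates $z_1$ on $C$ and $z_2$ on $X$, centered at the images of $p$, on balls of uniform size. We can also choose a frame of $L|_C$ whose norm has logarithm $O(|z_1|^2)$. Then $z = (\sqrt t \, z_1, z_2)$ identifies a neighborhood of $p$ with the unit ball of $\mathbb C^{n+1}$. On this ball, $\omega_t$ is equivalent to the Euclidean metric, and $L_t$ has a holomorphic frame $\sigma$ with norm bounded from above and below. All the constants are independent of $p$ and $t$.

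Let $\vartheta$ be a fixed cut-off function on the unit ball, equal to $1$ near the origin, and let $\psi = (n+1) \vartheta \log |z|^2 \leq 0$. The Ricci form of $\omega_t$ does not depend on $t$, so both this form and $dd^c \psi$ are bounded from below by a fixed multiple of $- \omega_t$. Neither of them changes when we replace $L$ by a power, keeping the same charts. Hence, for a large enough power independent of $p$ and $t$, the curvature of $L_t \otimes K_M^{-1}$ with weight $e^{-\psi}$ is at least $\frac12 \omega_t$.

Since $\omega_t$ is complete, Hörmander's estimate \cite[Chapter VIII]{Dem} gives a solution of $\overline\partial v = \overline\partial (\vartheta \sigma)$ with $\int_M |v|^2 e^{-\psi} \omega_t^{n+1} \lesssim 1$. This forces $v(p) = 0$. So $\vartheta \sigma - v$ is an element of $H$ of norm $\lesssim 1$, which takes the value $\sigma(p)$ at $p$.

Define a holomorphic map $\mathrm{ev}$ from the unit ball to $H^\ast$ by $s(z) = \langle \mathrm{ev}(z), s \rangle \, \sigma(z)$. The previous construction and the mean value inequality give
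\begin{equation} \label{eqeval}
\| \mathrm{ev}(0) \| \gtrsim 1, \qquad \| \mathrm{ev}(z) \| \lesssim 1 \quad \text{for } |z| \leq \tfrac12.
\end{equation}
Let $S \subset H$ be the closed subspace of sections vanishing to order at least $t$ along $\Sigma$, and let
$$
b = \frac{\| \mathrm{ev}|_S \|^2}{\| \mathrm{ev} \|^2}.
$$
This function does not depend on the frame, so it is defined on all of $M$. By \eqref{eqeval} and Cauchy's estimates, the first and second derivatives at $0$ of its numerator and denominator are uniformly bounded. Since $\log \| \mathrm{ev}|_S \|^2$ is plurisubharmonic, this proves the second property.

The codimension of $S$ is bounded by a number of twisted symmetric differentials along $C$:
$$
\operatorname{codim} S \; \leq \; \sum_{j=0}^{t-1} h^0 \left( C, \; (S^j \Omega_X \otimes L^{t+1})|_C \right).
$$
For some integer $k$, there is an injective morphism of sheaves $\Omega_X|_C \longrightarrow (L^k|_C)^{\oplus n}$. Thus each term of the sum is at most $\binom{j+n-1}{n-1} h^0(C, L^{kj + t + 1}) \lesssim t^n$, and $\operatorname{codim} S \lesssim t^{n+1}$.

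If $(s_i)$ is an orthonormal basis of $S^\perp$, then \eqref{eqeval} gives $1 - b \lesssim \sum_i |s_i|^2$. This yields the integral bound of the first property. Each $|s_i|$ tends to $0$ at infinity by the mean value inequality, so $b$ tends to $1$. Finally, $\{ b = 0 \}$ is the base locus of $S$, it is compact by the first property, and $\mathrm{ev}|_S$ vanishes to order $t$ along $\Sigma$.
\end{proof}

The next lemma is the only place where we use the point $x_0$ of Lemma \ref{lemreduction}.

\begin{lem} \label{lemisolated}
For all $x \in \tC$ outside the preimage of a finite subset of $C$ (depending on $t$), the point $x$ is an isolated zero of the function $b(x, \cdot)$ on $\tX$.
\end{lem}

\begin{proof}
The fibers of $\{ b = 0 \} \longrightarrow C$ are compact analytic subsets of $\tX$, so the claim holds for $x = x_0$. The points of $\Sigma$ at which the fiber has positive dimension form an analytic subset of $\Sigma$, by semicontinuity of the fiber dimension. This subset is proper, hence finite.
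\end{proof}

\subsection{Construction of the metrics} \label{sectmetrics}

Let $D = \{ b < \frac12 \} \subset M$. By Proposition \ref{propbergman}, this open set is relatively compact, and
\begin{equation} \label{eqvolume}
\int_D \omega_1 \wedge \omega_2^n \lesssim t^n.
\end{equation}
For any $V \subset \tC$, we denote by $D_V$ the preimage of $D$ in $V \times \tX$. If $V$ is relatively compact, the projection $D_V \longrightarrow D$ has fibers of cardinality bounded in terms of $V$ only.

Fix a smooth convex function $\tau$ on $\mathbb R$, with $\tau(s) = 0$ for $s \leq -1$ and $\tau(s) = s$ for $s \geq 1$. Fix also a smooth function $\Phi$ with $0 \leq \Phi' \leq 1$, such that $\Phi(s) = s + 2$ for $s \leq -3$ and $\Phi(s) = 0$ for $s \geq -1$. Let $\lambda \geq 8$, and let $\zeta : \tC \longrightarrow [0,1]$ be a smooth function, either compactly supported or identically equal to $1$. We define on $W$
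$$
r_\zeta = - \lambda \zeta + \tau(\log b + \lambda \zeta), \qquad \varphi_\zeta = \Phi(r_\zeta).
$$
The function $r_\zeta$ is smooth, including along $\{ b = 0 \}$, and
\begin{equation} \label{eqmax}
\max(\log b, - \lambda \zeta) \; \leq \; r_\zeta \; \leq \; \max(\log b, - \lambda \zeta) + 1.
\end{equation}
Therefore $- \lambda \leq \varphi_\zeta \leq 0$, and the support of $\varphi_\zeta$ lies in $\{ b \leq e^{-1} \} \cap (\supp \zeta \times \tX)$. This support is compact in $W$ if $\zeta$ has compact support.

\begin{lem} \label{lempositive}
There are constants $a_0 \geq 1$ and $a_\zeta \geq 0$, independent of $t$ and $\lambda$, such that the form $\theta_\zeta = a_0 \, \omega_t + a_\zeta \lambda \, \omega_1$ satisfies
$$
\theta_\zeta + dd^c \varphi_\zeta \geq \omega_t.
$$
The constant $a_0$ does not depend on $\zeta$, and $a_\zeta = 0$ if $\zeta \equiv 1$.
\end{lem}

\begin{proof}
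Write $r = r_\zeta$, and $\tau' = \tau'(\log b + \lambda \zeta) \in [0,1]$. Since $\tau$ is convex, we have
$$
dr = \tau' \, d \log b - (1 - \tau') \lambda \, d\zeta, \qquad dd^c r \geq \tau' \, dd^c \log b - (1 - \tau') \lambda \, dd^c \zeta.
$$
In $dd^c \varphi_\zeta = \Phi'(r) \, dd^c r + \Phi''(r) \, dr \wedge d^c r$, the first term thus has a lower bound of the required form, by Proposition \ref{propbergman}.

The second term vanishes unless $r \geq -3$, so consider such a point. If $\tau' > 0$, then $r \leq \log b + 2$ by \eqref{eqmax}. So $b \geq e^{-5}$, and $d \log b \wedge d^c \log b \lesssim \omega_t$. If $\tau' < 1$, then $r \leq - \lambda \zeta + 2$, so $\lambda \zeta \leq 5$. A non-negative smooth function with compact support satisfies $|d\zeta|^2 \lesssim \zeta$, hence $\lambda^2 d\zeta \wedge d^c \zeta \lesssim \lambda \, \omega_1$ in this case, with a constant depending on $\zeta$. Together, these estimates bound $dr \wedge d^c r$ as required.
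\end{proof}

For $\zeta \equiv 1$, the function $\varphi_\zeta$ is $\Gamma$-invariant. We denote it by $\varphi$, and we set
$$
\Omega = a_0 \, \omega_t + dd^c \varphi \; \geq \; \omega_t, \qquad \kappa = - \frac{\varphi}{\lambda} \in [0,1].
$$
Thus $\Omega$ is a Kähler form on $M$, and $\kappa$ has compact support in $D$.

\begin{prop} \label{propmasses}
We have the following estimates:
\begin{align}
\int_D \omega_1 \wedge \Omega^n & \lesssim t^n, \label{equpper} \\
\int_M d\varphi \wedge d^c \varphi \wedge \Omega^n & \lesssim \lambda \, t^{n+1}, \label{eqenergy} \\
\int_M \kappa \, \omega_1 \wedge \Omega^n & \gtrsim t^n. \label{eqlower}
\end{align}
\end{prop}

\begin{proof}
Since $\varphi$ has compact support in $D$, Stokes' formula and \eqref{eqvolume} give
$$
\int_D \omega_1 \wedge \Omega^n = a_0^n \int_D \omega_1 \wedge \omega_2^n \lesssim t^n, \qquad \int_D \Omega^{n+1} = a_0^{n+1} \int_D \omega_t^{n+1} \lesssim t^{n+1}.
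$$
The first inequality is \eqref{equpper}. The second one implies \eqref{eqenergy}, because $dd^c \varphi \leq \Omega$ and
$$
\int_M d\varphi \wedge d^c \varphi \wedge \Omega^n = \int_M (- \varphi) \, dd^c \varphi \wedge \Omega^n \leq \lambda \int_D \Omega^{n+1}.
$$

To prove \eqref{eqlower}, we work on a fiber $\{ x \} \times \tX$, with $x$ as in Lemma \ref{lemisolated}. Let $O$ be the relatively compact open subset of this fiber where $\log b < 2 - \lambda$. On $O$, we have $\varphi \leq 4 - \lambda$, so $\kappa \geq \frac12$. By Fubini's theorem, it suffices to show that $\int_O \Omega^n \geq t^n$.

For $\lambda' \geq \lambda$, let $\varphi'$ and $\Omega'$ be defined with $\lambda'$ instead of $\lambda$. The functions $\varphi$ and $\varphi'$ agree outside the compact subset $\{ \log b \leq 1 - \lambda \}$ of $O$, so
$$
\int_O \Omega^n = \int_O \Omega'^{\,n}.
$$
Take a small ball centered at $x$, contained in $O$, on which $b(x, \cdot)$ vanishes only at $x$, and write $\omega = dd^c w$ on this ball. As $\lambda' \longrightarrow + \infty$, the plurisubharmonic functions $a_0 w + \varphi'$ decrease to $a_0 w + \log b(x, \cdot) + 2$. This limit is locally bounded away from $x$, and is at most $t \log |y - x|^2 + O(1)$ near $x$. By \cite[Chapter III, \S 4 and \S 7]{Dem}, the measures $\Omega'^{\,n}$ converge weakly on the ball to its Monge-Ampère measure, which has mass at least $t^n$ at $x$. This gives the result.
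\end{proof}

\section{Construction of the invariant mean} \label{sectmean}

Let $\mathcal F$ be the space of smooth bounded functions $f : \tX \longrightarrow \mathbb R$ with $\int_{\tX} |df|^{2n} \omega^n < + \infty$. We are going to construct a $\Gamma$-invariant mean on $\mathcal F$. In this section, we take
$$
\lambda = A \, t,
$$
where $A \geq 8$. The notation $o(\cdot)$ refers to the limit $t \longrightarrow + \infty$, with $A$ and all other data fixed.

\subsection{Extensions of small energy}

Let $f \in \mathcal F$, and let $V \subset \tC$ be a relatively compact open subset. A \emph{good extension of $f$ over $V$} is a family of locally Lipschitz functions $u = u_t$ on $V \times \tX$, such that $|u| \leq \| f \|_\infty$, $u = f$ outside $D_V$, and
$$
\int_{D_V} du \wedge d^c u \wedge \Omega^n = o(t^n).
$$

To construct one, choose $\zeta$ with compact support, equal to $1$ on $V$, and a relatively compact open neighborhood $K$ of $\supp \zeta$. For each $t$, choose an open set $U \subset W$ with smooth boundary, such that $\supp \varphi_\zeta \subset U \Subset D_K$. Let $E_\zeta f$ be the continuous function which equals $f$ outside $U$, and which is harmonic on $U$ for the metric $\theta_\zeta + dd^c \varphi_\zeta$. The operator $E_\zeta$ is linear, and $\inf f \leq E_\zeta f \leq \sup f$ by the maximum principle.

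\begin{lem} \label{lemexistence}
The family $u = E_\zeta f$ is a good extension of $f$ over $V$.
\end{lem}

\begin{proof}
Over $V$, we have $\varphi_\zeta = \varphi$, so $\Omega \leq \theta_\zeta + dd^c \varphi_\zeta$. We apply Proposition \ref{propmonotone} on $U$, and we use that $u = f$ and $dd^c \varphi_\zeta = 0$ outside $U$. This gives
$$
\int_{D_V} du \wedge d^c u \wedge \Omega^n \; \leq \; \int_{D_K} df \wedge d^c f \wedge \theta_\zeta^n \; \lesssim \; A \, t \int_{D_K} |df|^2 \, \omega_1 \wedge \omega_2^n.
$$
For the last inequality, note that $df \wedge d^c f \wedge \omega_2^n = 0$, since $f$ is a function on $\tX$. Now let $Q \subset \tX$ be compact. By Hölder's inequality and \eqref{eqvolume},
$$
\int_{D_K} |df|^2 \, \omega_1 \wedge \omega_2^n \; \lesssim \; \int_Q |df|^2 \omega^n + t^{n-1} \left( \int_{\tX \setminus Q} |df|^{2n} \omega^n \right)^{1/n},
$$
with a constant independent of $Q$. The first term is $o(t^{n-1})$ because $n \geq 2$. The last integral is arbitrarily small for large $Q$. Hence the left hand side is $o(t^{n-1})$, which proves the lemma.
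\end{proof}

The operators $E_\zeta$ are not $\Gamma$-equivariant. The next lemma shows that this does not matter in the limit.

\begin{lem} \label{lemuniqueness}
If $u$ and $u'$ are two good extensions of $f$ over $V$, then
$$
\int_{D_V} |u - u'| \, \omega_1 \wedge \Omega^n = o(t^n).
$$
\end{lem}

\begin{proof}
Let $h = u - u'$. This function is bounded independently of $t$, and has compact support on each fiber $\{ x \} \times \tX$. On such a fiber, we have $\Omega = a_0 \omega + dd^c \varphi \geq \omega$, so
$$
\Omega^n = (a_0 \omega)^n + dd^c \varphi \wedge T, \quad \text{where} \quad 0 \leq T = \sum_{j=0}^{n-1} \Omega^j \wedge (a_0 \omega)^{n-1-j} \lesssim \Omega^{n-1}.
$$
Integrating by parts on the fiber, we get
$$
\int h^2 \, \Omega^n = a_0^n \int h^2 \omega^n - 2 \int h \, dh \wedge d^c \varphi \wedge T.
$$
Since $\Gamma$ is non-amenable, the bottom of the spectrum of $\tX$ is positive by Brooks' theorem \cite{Bro81}. Hence $\int h^2 \omega^n \lesssim \int dh \wedge d^c h \wedge \Omega^{n-1}$. We apply the Cauchy-Schwarz inequality to the last term, and integrate over $x \in V$, to obtain
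$$
\int_{D_V} h^2 \, \omega_1 \wedge \Omega^n \; \lesssim \; I(h) + \| h \|_\infty \, I(h)^{1/2} I(\varphi)^{1/2},
$$
where $I(v) = \int_{D_V} dv \wedge d^c v \wedge \omega_1 \wedge \Omega^{n-1}$.

We now use the inequality $\omega_1 \leq \Omega / t$. It gives $I(h) = o(t^{n-1})$ by the definition of good extensions, and $I(\varphi) \lesssim A \, t^{n+1}$ by \eqref{eqenergy}. Thus $\int_{D_V} h^2 \, \omega_1 \wedge \Omega^n = o(t^n)$. We conclude by the Cauchy-Schwarz inequality and \eqref{equpper}.
\end{proof}

\subsection{Almost invariant means}

Let $\chi \geq 0$ be a smooth function with compact support on $\tC$, such that $\sum_{\gamma \in \Gamma} \chi \circ \gamma = 1$. Fix a compactly supported $\zeta_0$ equal to $1$ near $\supp \chi$. Let
$$
v_t = \int_W \chi \, \kappa \, \omega_1 \wedge \Omega^n = \int_M \kappa \, \omega_1 \wedge \Omega^n.
$$
By \eqref{eqlower}, we have $v_t \gtrsim t^n$, with a constant independent of $A$. The formula
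$$
\mm_{A,t}(f) = \frac{1}{v_t} \int_W (E_{\zeta_0} f) \, \chi \, \kappa \, \omega_1 \wedge \Omega^n
$$
defines a mean on $\mathcal F$.

\begin{prop} \label{propalmost}
For any $\gamma \in \Gamma$, there is a constant $c_\gamma$, independent of $A$, such that for all $f \in \mathcal F$,
$$
\limsup_{t \rightarrow + \infty} \, \left| \mm_{A,t}(f \circ \gamma) - \mm_{A,t}(f) \right| \; \leq \; \frac{c_\gamma \, \| f \|_\infty}{\sqrt A}.
$$
\end{prop}

\begin{proof}
The $2$-form $(\chi \circ \gamma^{-1} - \chi) \, \omega_1$ has compact support and integral zero on the connected Riemann surface $\tC$. It is therefore equal to $d\eta$, for some compactly supported real $1$-form $\eta$. Let $V \subset \tC$ be a relatively compact open set containing the supports of $\eta$, $\chi$ and $\chi \circ \gamma^{-1}$. These choices depend only on $\gamma$.

Let $u$ be a good extension of $f$ over $V$. Since $\Omega$ and the preimage of $D$ are invariant under the diagonal action, $u \circ \gamma$ is a good extension of $f \circ \gamma$ over $\gamma^{-1} V$. Both $V$ and $\gamma^{-1} V$ contain $\supp \chi$. By Lemmas \ref{lemexistence} and \ref{lemuniqueness}, we can thus use $u$ and $u \circ \gamma$ to compute $\mm_{A,t}(f)$ and $\mm_{A,t}(f \circ \gamma)$, up to an error $o(1)$. A change of variables and Stokes' formula then give
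\begin{align*}
\mm_{A,t}(f \circ \gamma) - \mm_{A,t}(f) & = \frac{1}{v_t} \int_W u \kappa \, d\eta \wedge \Omega^n + o(1) \\
& = - \frac{1}{v_t} \int_{D_V} d(u \kappa) \wedge \eta \wedge \Omega^n + o(1).
\end{align*}
Since $\eta$ comes from $\tC$, we have $i \, \eta^{1,0} \wedge \eta^{0,1} \lesssim \omega_1$. By the Cauchy-Schwarz inequality, the last integral is therefore bounded, up to a constant depending on $\gamma$, by
$$
\left( \int_{D_V} d(u \kappa) \wedge d^c (u \kappa) \wedge \Omega^n \right)^{1/2} \left( \int_{D_V} \omega_1 \wedge \Omega^n \right)^{1/2}.
$$
The second factor is $\lesssim t^{n/2}$ by \eqref{equpper}. For the first one, we write $d(u \kappa) = \kappa \, du - \lambda^{-1} u \, d\varphi$. Since $u$ is a good extension, \eqref{eqenergy} gives
$$
\int_{D_V} d(u \kappa) \wedge d^c (u \kappa) \wedge \Omega^n \; \lesssim \; o(t^n) + \| f \|_\infty^2 \, \frac{t^{n+1}}{\lambda} \; = \; o(t^n) + \| f \|_\infty^2 \, \frac{t^n}{A}.
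$$
The result follows, as $v_t \gtrsim t^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmean}]
Fix a non-principal ultrafilter on the integers. For $f \in \mathcal F$, set $\mm(f) = \lim_A \lim_t \mm_{A,t}(f)$, both limits being taken along this ultrafilter. This is a mean on $\mathcal F$, and it is $\Gamma$-invariant by Proposition \ref{propalmost}.

It remains to go from $\mathcal F$ to $\mathcal B_{2n}(\Gamma)$. Let $\chi_0 \geq 0$ be a smooth function with compact support on $\tX$, whose translates have sum $1$. For $f \in \mathcal B_{2n}(\Gamma)$, let
$$
\widehat f(y) = \sum_{g \in \Gamma} f(g) \, \chi_0(g^{-1} y).
$$
On $g \cdot \supp \chi_0$, we have $|d \widehat f \,| \lesssim \sum_s |f(gs) - f(g)|$, where $s$ ranges over the finite set of elements such that $s \cdot \supp \chi_0$ meets $\supp \chi_0$. Hence $\widehat f \in \mathcal F$. The map $f \longmapsto \widehat f$ is linear, commutes with left translations, and satisfies $\inf f \leq \widehat f \leq \sup f$. So $f \longmapsto \mm(\widehat f \,)$ is the required mean.
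\end{proof}

\section{Groups acting on hyperbolic spaces}

\subsection{Size of the boundary}

Let $(Y, o)$ be a pointed proper geodesic Gromov hyperbolic space, and let $\Gamma$ act on $Y$ properly and by isometries. The action is \emph{non-elementary} if $\Gamma$ contains two loxodromic elements with no common fixed point in $\partial Y$. For a subgroup of a hyperbolic group acting on the Cayley graph, this means that it is not virtually cyclic. A probability measure on $\partial Y$ preserved by a loxodromic element is carried by its two fixed points. Hence a non-elementary group preserves no probability measure on $\partial Y$.

We write $|g| = d(o, go)$, and we denote by $( \cdot | \cdot )$ the Gromov product at $o$. For $R > 0$, the \emph{shadow} of $g$ is
$$
\mathcal O_R(g) = \left\{ \xi \in \partial Y \; ; \; (\xi \,|\, go) \geq |g| - R \right\}.
$$
Any two points of $\mathcal O_R(g)$ have Gromov product at least $|g| - R - O(1)$.

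\begin{prop} \label{propshadows}
Let $X$ be a projective manifold, and let $\rho : \pi_1(X) \longrightarrow \Gamma$ be onto, with $n = \sh(\rho) \geq 2$. Assume that $\Gamma$ has a proper non-elementary action on $Y$ as above. Then, for any metric $\delta$ inducing the topology of $\partial Y$, there exists $R > 0$ such that
$$
\sum_{g \in \Gamma} \left( \diam_\delta \mathcal O_R(g) \right)^{2n} = + \infty.
$$
\end{prop}

\begin{proof}
Fix two distinct points $\xi_1, \xi_2 \in \partial Y$. By hyperbolicity, $\min_i (\xi_i \,|\, g^{-1} o)$ is bounded independently of $g$. Choose $i$ realizing the minimum, and let $\beta(g) = g \xi_i$. Then $\beta(g) \in \mathcal O_{R_0}(g)$ for some fixed $R_0$. It follows that for any $s, \gamma \in \Gamma$, there exists $R$ such that for all $g$,
\begin{equation} \label{eqbeta}
\beta(g), \, \beta(gs) \in \mathcal O_R(g) \qquad \text{and} \qquad \beta(\gamma g), \, \gamma \beta(g) \in \mathcal O_R(\gamma g).
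\end{equation}

Assume that the series converges for every $R$. The first part of \eqref{eqbeta} shows that $h \circ \beta \in \mathcal B_{2n}(\Gamma)$ for any Lipschitz function $h$ on $(\partial Y, \delta)$.

The invariant mean $\mm$ of Theorem \ref{thmmean} extends by continuity to the uniform closure of $\mathcal B_{2n}(\Gamma)$. This closure contains $h \circ \beta$ for any continuous $h$, so $h \longmapsto \mm(h \circ \beta)$ is a probability measure on $\partial Y$. The closure also contains the functions tending to $0$ at infinity. The mean vanishes on them, because it is invariant and $\Gamma$ is infinite.

By the second part of \eqref{eqbeta}, the function $g \longmapsto h(\gamma \beta(g)) - h(\beta(\gamma g))$ tends to $0$ at infinity. Hence our measure is $\Gamma$-invariant, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmcat}]
By Bourdon \cite{Bou95}, the formula $\delta(\xi, \xi') = e^{-(\xi | \xi')}$ defines a metric on the boundary of a $\mathrm{CAT}(-1)$ space. For this metric, $\diam_\delta \mathcal O_R(g) = O(e^{-|g|})$ for each $R$. We conclude by Proposition \ref{propshadows}.
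\end{proof}

Now let $Y$ be a Cayley graph of a non-elementary hyperbolic group $G$. Fix a visual metric $\delta_0$ on $\partial G$, comparable to $e^{- \varepsilon ( \cdot | \cdot )}$. Recall that a metric is \emph{Ahlfors $q$-regular} if there is a measure $\nu$ giving a mass comparable to $r^q$ to every ball whose radius $r$ is at most the diameter. By definition, $\Confdim(\partial G)$ is the infimum of the $q > 0$ for which $\partial G$ carries an Ahlfors $q$-regular metric quasisymmetric to $\delta_0$.

\begin{proof}[Proof of Theorem \ref{thmconf}]
Assume that $n = \sh(\rho) \geq 2$, and that there is such a metric $\delta$ with $q < 2n$. Following \cite{BP03}, we show that the series of Proposition \ref{propshadows} converges for all $R$, even when it is summed over the whole of $G$. This will be a contradiction.

We may take $R$ large enough for all the shadows to be non-empty. Each $\mathcal O_R(g)$ is then contained in a $\delta_0$-ball $B_g$ centered at one of its points, of radius $c \, e^{- \varepsilon |g|}$, where $c$ depends on $R$. If $\xi \in B_g$, then $g$ is at bounded distance from the point at time $|g|$ of a geodesic ray going from $o$ to $\xi$. Hence the balls $B_g$ with $|g| = k$ have multiplicity bounded independently of $k$.

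By quasisymmetry, $B_g$ contains a $\delta$-ball of radius comparable to $\diam_\delta B_g$. Therefore
$$
\sum_{|g| = k} (\diam_\delta B_g)^q = O \Big( \sum_{|g| = k} \nu(B_g) \Big) = O(1).
$$
Since $\partial G$ is compact and uniformly perfect, the identity map $(\partial G, \delta_0) \longrightarrow (\partial G, \delta)$ is Hölder continuous \cite[Chapter 11]{Hei01}. Thus $\diam_\delta B_g = O(e^{- \alpha |g|})$ for some $\alpha > 0$, and
$$
\sum_{|g| = k} (\diam_\delta B_g)^{2n} = O \left( e^{- \alpha (2n - q) k} \right).
$$
This is summable in $k$, which ends the proof.
\end{proof}

\subsection{Fibrations and entire curves}

\begin{proof}[Proof of Corollary \ref{corolfib}]
Let $\Gamma$ be the image of $\rho$. By Theorem \ref{thmconf}, the Shafarevich variety is a curve $B$, which we take smooth and projective. The Shafarevich map is a morphism. Indeed, a point of indeterminacy would lie in the closure of every general fiber, whereas these fibers are compact and disjoint.

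Let $F$ be a general fiber. Give each point of $B$ the multiplicity equal to the greatest common divisor of the multiplicities of its fiber. We then have an exact sequence \cite{CKO03}
$$
\pi_1(F) \longrightarrow \pi_1(X) \longrightarrow \pi_1^{orb}(B) \longrightarrow 1.
$$
The group $N = \rho(\pi_1(F))$ is finite and normal in $\Gamma$, and $\Gamma / N$ is a quotient of $\pi_1^{orb}(B)$. This last group is thus non-amenable, so the orbifold $B$ is hyperbolic. If $\rho$ is the identity, we get $\pi_1(X) / N \simeq \pi_1^{orb}(B)$, which is the second assertion.
\end{proof}

In the situation of Corollary \ref{corolfib}, the orbifold pluricanonical forms of $B$ pull back to non-zero symmetric differentials on $X$, and every entire curve of $X$ lies in a fiber.

\begin{rem}
In a recent preprint, Guo, Hou and Xie \cite[Theorem 1.1]{GHX26} prove that a surface of general type has no Zariski dense entire curve. Granting their result, which is used nowhere else in this paper, we can go one dimension further: \emph{if $G$ is a torsion free hyperbolic group with $\Confdim(\partial G) < 6$, then a projective manifold $X$ with a non-elementary homomorphism $\rho : \pi_1(X) \longrightarrow G$ has no Zariski dense entire curve.}

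Indeed, let $X' \longrightarrow Z$ be a model of the Shafarevich map, with $X'$ and $Z$ smooth and projective. By Theorem \ref{thmconf}, we have $1 \leq \dim Z \leq 2$. Since $G$ is torsion free, $\rho$ is trivial on the general fiber, so it descends to the open subset of $Z$ over which the map is smooth. The meridian of each missing divisor has a non-zero power which lifts to a meridian in $X'$, so its image in $G$ is also trivial. Hence $\rho$ factors through $\pi_1(Z)$, and no curve through a very general point of $Z$ is $\rho$-finite.

It follows that $Z$ is not uniruled, and that $\pi_1(Z)$ is not virtually abelian. Moreover, $Z$ has no elliptic fibration, since a non-elementary subgroup of $G$ has no infinite abelian normal subgroup. By the classification of curves and surfaces, $Z$ is of general type. A Zariski dense entire curve in $X$ would give one in $Z$, which is impossible.
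\end{rem}

\subsection{Complex hyperbolic manifolds}

For a quasi-projective manifold, we define $\rho$-finite subvarieties as in Section \ref{sectshaf}. As before, $\sh(\rho)$ is the codimension of the largest one through a very general point.

\begin{proof}[Proof of Corollary \ref{corolball}]
Assume first that $X$ has Picard number one. The Shafarevich variety has positive dimension, so pulling back one of its divisors gives a non-zero effective divisor on $X$ which is disjoint from some general fiber. This divisor is ample, so the fiber is a point. Hence $\sh(\rho) = n$, and Theorem \ref{thmconf} gives the first assertion.

Now let $X$ be a ball quotient as in the second assertion, and let $\overline X$ be its toroidal compactification (see \cite[Section 2]{Cad16}). It is a projective manifold, whose boundary is a disjoint union of abelian varieties. The group of each cusp is a lattice in the Heisenberg group of dimension $2n - 1$, and its center is generated by the meridian of the corresponding boundary component.

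A nilpotent subgroup of $G$ is virtually cyclic. Hence some finite index subgroup of the cusp group has abelian image under $\rho$. Since $n \geq 2$, the commutator subgroup of this subgroup is a non-trivial subgroup of the center. Thus there is an integer $l \geq 1$ such that $\rho$ kills the $l$-th powers of all the meridians.

By Kawamata's covering lemma \cite[Proposition 4.1.12]{Laz04}, there is a finite surjective map $\pi : X' \longrightarrow \overline X$ from a projective manifold, whose ramification orders over the boundary are all divisible by $l$. The homomorphism induced by $\rho$ on $\pi_1(\pi^{-1}(X))$ kills the meridians, so it descends to $\rho' : \pi_1(X') \longrightarrow G$.

A dominant morphism of normal varieties induces a map of fundamental groups whose image has finite index. Hence the image of $\rho'$ is non-elementary. For the same reason, a subvariety $Z' \subset X'$ meeting $\pi^{-1}(X)$ is $\rho'$-finite if and only if $\pi(Z') \cap X$ is $\rho$-finite. Therefore $\sh(\rho) = \sh(\rho')$, and we apply Theorem \ref{thmconf} to $\rho'$.
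\end{proof}

\end{document}
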